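\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\title{On the finite-time blow-up of stochastic Boussinesq equations with cylindrical multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vs}{\varsigma}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
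\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\begin{abstract}
We show that transport noise does not prevent singularities in the two-dimensional inviscid Boussinesq equations. Given any divergence-free noise fields in a Gevrey class, of arbitrary intensity and possibly degenerate, we construct deterministic $C^\infty$ initial data whose solution blows up before a prescribed time with probability as close to one as we wish. The data are explicit sums of nested waves, and neither symmetry nor boundary is used. The result follows from a pathwise theorem which only requires the noise to be H\"older continuous in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The inviscid Boussinesq system describes a fluid driven by buoyancy, and it is a basic model for the formation of fronts. Whether a front can become singular in finite time was an open problem for decades. Chen and Hou \cite{CH} proved blow-up from smooth data in the presence of a boundary, with computer assistance. In the plane, Elgindi and Pasqualotto \cite{EP} proved it for $C^{1,\alpha}$ data.

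A different approach, in which each layer of a cascade amplifies a much finer one, was developed by C\'ordoba, Mart\'inez-Zoroa and their collaborators \cite{CMZ,CM}. For the Boussinesq system it gave blow-up with a H\"older force \cite{CLM} and then with a smooth force \cite{AlB}. After the construction of unforced singularities for the 3D Euler equations \cite{OAI,Zh}, Chen, Hou and Xiang \cite{CHX} obtained blow-up for the unforced Boussinesq system on $\T^2$ from smooth data. Shao, Wei and Zhang extended this to $\R^2$ and to axisymmetric Euler flows \cite{SWZ}.

It is natural to ask whether these singularities survive the random effect of unresolved scales. Holm \cite{Holm} modelled this effect by a transport noise which respects the geometry of the equations; see also \cite{CFH}. Alonso-Or\'an and Bethencourt de Le\'on \cite{AB} derived the corresponding Boussinesq system, proved that it is locally well-posed, and asked whether the noise could prevent or mitigate singularities.

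There are reasons to hope that it does. Transport noise restores uniqueness for linear transport \cite{FGP}. When it is rough in space it does so for some 2D fluid models \cite{CoM,JL}. Suitably chosen noises suppress or delay blow-up with high probability in 3D fluids \cite{FL,Ag,JR}. In the opposite direction, blow-up is known to persist for one-dimensional models \cite{ABT,CrH,AGMT}, where it can be read from a scalar quantity along one characteristic. We know of no published result of this kind for the Boussinesq system.

The deterministic constructions do not settle the matter. In the unforced cascades, each new layer and the corrections to the initial data are computed from the future of the solution built so far. With noise, this procedure would give data that depend on the whole Brownian path. The goal of this paper is to construct a cascade whose data are fixed in advance.

\subsection*{Main results.} On $\T^2=\R^2/(2\pi\mathbb Z)^2$ we consider the system of \cite{AB},
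\begin{align}
\dd\omega+u\cdot\nabla\omega\,\dd t+\sum_{i=1}^\infty\xi_i\cdot\nabla\omega\circ\dd B^i_t&=\partial_1\theta\,\dd t,\label{eq:1}\\
\dd\theta+u\cdot\nabla\theta\,\dd t+\sum_{i=1}^\infty\xi_i\cdot\nabla\theta\circ\dd B^i_t&=0,\label{eq:2}
\end{align}
where $u=\nabla^\perp\Delta^{-1}\omega$ and the $B^i$ are independent Brownian motions. We write
$\|f\|_{s,\varrho}=\sup_{m\ge0}\varrho^m m!^{-s}\|\nabla^mf\|_{L^\infty}$, and we assume that
\begin{equation}\label{eq:xi}
\nabla\cdot\xi_i=0,\qquad \sum_{i=1}^\infty\|\xi_i\|_{s_0,\varrho_0}^2<\infty\quad\text{for some } s_0\ge1,\ \varrho_0>0 .
\end{equation}
This allows any finite family of trigonometric or analytic fields, as well as fields with compact support. By \cite{AB}, data in $H^2\times H^3$ have a unique maximal solution. If its lifespan $\tau_{max}$ is finite, then $\int_0^{\tau_{max}}(\|\nabla u\|_{L^\infty}+\|\nabla\theta\|_{L^\infty})\,\dd t=\infty$.

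\begin{theorem}\label{th:main}
Assume \eqref{eq:xi}. For every $T>0$ and $\varepsilon\in(0,1)$ there are deterministic $\omega_0,\theta_0\in C^\infty(\T^2)$, with $\omega_0$ of zero mean, such that the maximal solution of \eqref{eq:1}-\eqref{eq:2} satisfies
\[\mathbb P(\tau_{max}\le T)\ge1-\varepsilon .\]
\end{theorem}

Thus no noise satisfying \eqref{eq:xi} makes the system globally well-posed, in $H^2\times H^3$ or in any smoother Sobolev class. The noise enters the proof only through its flow $\Phi_t$, which turns \eqref{eq:1}-\eqref{eq:2} into the pathwise system \eqref{eq:path} below. We call a family $(\Phi_t)_{0\le t\le T_0}$ of area-preserving diffeomorphisms \emph{$\eta$-admissible} if
\begin{equation}\label{eq:adm}
\Phi_0=\id,\qquad \|\Phi_t-\Phi_{t'}\|_{s,\varrho}\le\eta|t-t'|^{1/3}\quad(0\le t,t'\le T_0).
\end{equation}

\begin{theorem}\label{th:path}
Let $s\ge2$, $\varrho>0$ and $\varepsilon\in(0,1)$. There are $T_0,\eta>0$, a smooth stratification $\theta_0=\theta_0(y_2)$, and a probability measure $\mu$ on a compact set of mean-zero functions in $C^\infty(\T^2)$, with the following property. For every $\eta$-admissible $\Phi$, the lifespan $T^*$ of the smooth solution of \eqref{eq:path} satisfies
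\[\mu\{\omega_0:\ T^*(\Phi,\omega_0,\theta_0)\le T_0\}\ge1-\varepsilon .\]
\end{theorem}

\begin{remark}
In Theorem \ref{th:main} the noise is given first and the data are large. Results on delayed blow-up fix a set of data and then choose the noise, so there is no conflict. In Theorem \ref{th:path} the measure $\mu$ does not depend on $\Phi$. The existence of a singularity for $\Phi=\id$ is due to \cite{CHX}.
\end{remark}

Let us describe the construction. It proceeds by stages of three waves each. The first wave grows exponentially until its amplitude crosses a threshold. Its shear then turns the crests of the second wave towards the horizontal, by the Orr mechanism \cite{Orr}. The third wave crosses over at a moment when these crests are almost horizontal, and shortly afterwards its vorticity vanishes. For an instant we have a steep, unstable and nearly horizontal stratification without shear. It amplifies the first wave of the next stage by a huge factor.

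The moments involved depend on the noise. We therefore give the second and third waves many different amplitudes, on different plateaus of their profiles, and show that for every path one combination succeeds before any other gets out of control. The strong shear layers that appear are liable to Kelvin--Helmholtz instability. We avoid exciting it by keeping every wave uniform along the crests of its recent predecessors.

Several ingredients come from earlier work. The amplitude equations are those of classical plane-wave stability theory \cite{CC}. The cascade strategy is that of \cite{CMZ,CM}. Profiles with flat parts, and layers whose vorticity returns to zero, are used in \cite{AlB,CLM}. Amplification by an accelerating inclined shear, which is close to our Lemma \ref{lem:peak}, is the main idea of \cite{CHX}; we know that paper through the account in \cite{SWZ}. Gevrey estimates with the phases as independent variables appear in \cite{OAI,SWZ}. What we add is a cascade that needs no tuning to the path, together with a justification of it that needs no correction of the data.

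\subsection*{Plan of the paper.}
\begin{itemize}[leftmargin=*]
\item Section \ref{sec:lag} removes the noise and writes the system in Lagrangian form.
\item Section \ref{sec:prel} fixes the notation and the parameters, and states two Gevrey estimates.
\item Section \ref{sec:ode} analyses one stage of the cascade at the level of the amplitude equations.
\item Section \ref{sec:pde} defines the data and shows that the exact solutions follow the amplitude equations.
\item Section \ref{sec:proofs} proves the two theorems, and Section \ref{sec:concl} lists some open problems.
\item Appendix \ref{app} contains the proofs of the Gevrey estimates.
\end{itemize}

\section{The stochastic Boussinesq equations in Lagrangian form}\label{sec:lag}

\subsection{Removing the noise}
The equation $\dd\Phi_t=\sum_i\xi_i(\Phi_t)\circ\dd B^i_t$, $\Phi_0=\id$, defines a flow of smooth area-preserving diffeomorphisms \cite{Ku}. Let $D$ be the gradient and $\{f,g\}=D_1fD_2g-D_2fD_1g$. The functions $\tilde\omega=\omega\circ\Phi_t$ and $\tilde\theta=\theta\circ\Phi_t$ are governed by
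\begin{equation}\label{eq:path}
\partial_t\tilde\omega+\tilde u\cdot D\tilde\omega=\{\tilde\theta,\Phi^2_t\},\qquad
\partial_t\tilde\theta+\tilde u\cdot D\tilde\theta=0,\qquad
\tilde u=(D\Phi_t)^{-1}\big(\nabla^\perp\Delta^{-1}(\tilde\omega\circ\Phi_t^{-1})\big)\circ\Phi_t ,
\end{equation}
where $\Phi^2$ is the vertical component of $\Phi$.

This system makes sense for any continuous family of smooth area-preserving diffeomorphisms. The field $\tilde u$ is divergence-free and has one more derivative than $\tilde\omega$, so the classical energy method \cite{MB} applies unchanged. Smooth data have a unique smooth solution on a maximal interval $[0,T^*)$, which continues as long as $\|\tilde u\|_{W^{1,\infty}}+\|D\tilde\theta\|_{L^\infty}$ is bounded. The time $T^*$ is lower semicontinuous in $\Phi$ and the data. On compact subintervals the solution depends continuously on them, and smoothly on parameters in the data.

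When $\Phi$ is the stochastic flow, this solution is adapted, and It\^o's formula shows that $(\tilde\omega,\tilde\theta)\circ\Phi_t^{-1}$ solves \eqref{eq:1}-\eqref{eq:2}. The uniqueness theorem of \cite{AB} gives
\begin{equation}\label{eq:life}
\tau_{max}=T^*\quad\text{almost surely.}
\end{equation}

\subsection{Lagrangian variables}
Let $Y(t,y)$ be the flow of $\tilde u$ and $\varpi=\tilde\omega\circ Y$. Put $g=D\Phi^TD\Phi$, $\mathsf c_b=\{D_b\Phi^a,\Phi^a\}$ and $\mathsf e=D\Phi^2$, with summation over repeated indices. The physical velocity along trajectories is $D\Phi_t(Y)\dot Y$. Computing its divergence and curl, we find that $Y(0)=y$ and
\begin{equation}\label{eq:N}
\cN(Y,\varpi):=\begin{pmatrix}\frac{\dd}{\dd t}\{Y_1,Y_2\}\\[2pt] g_{ab}(Y)\{\dot Y_b,Y_a\}+\mathsf c(Y)\cdot\dot Y-\varpi\\[2pt] \dot\varpi-\mathsf e_a(Y)\{\theta_0,Y_a\}\end{pmatrix}=0,\qquad
\int_{\T^2}D\Phi_t(Y)\dot Y\,\dd y=0 .
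\end{equation}
Define
\[\mathcal E_YZ=\Big(\{Z_1,Y_2\}+\{Y_1,Z_2\},\ g_{ab}(Y)\{Z_b,Y_a\}+\mathsf c(Y)\cdot Z,\ \int D\Phi_t(Y)Z\,\dd y\Big).\]
If $Y$ is an area-preserving diffeomorphism, the three entries are the divergence, the curl and the integral of the field $(D\Phi_t(Y)Z)\circ(\Phi_t\circ Y)^{-1}$, pulled back to the labels. Hence, for admissible $\Phi$ with $\eta T_0^{1/3}\le1$ and for $|DY|\le L$, $L\ge2$,
\begin{equation}\label{eq:ell}
\|Z\|_{H^1}\le L^C\|\mathcal E_YZ\|_{L^2}.
\end{equation}

\subsection{Plane waves}
We will take $\theta_0=-y_2$ near the origin. Let $F=D(\Phi_t\circ Y)$ along a trajectory, and let $\nu=(1,-P)$, $\nu^\perp=(P,1)$. A wave of very high frequency with phase $\nu\cdot y$ replaces $F$ by $F(I+\sigma\,\nu^\perp\otimes\nu)$ and adds $\Omega$ to the vorticity, where
\begin{equation}\label{eq:amp}
\dot\sigma=\Omega/|v|^2,\qquad\dot\Omega=v_2\,\sigma,\qquad v=F\nu^\perp .
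\end{equation}
This is justified in Section \ref{sec:pde}. The vector $v$ points along the crests of the wave, and $w=F(1,0)$ points along the isotherms. The wave changes $w$ into $w+\sigma v$. If the next wave has parameter $P-1/N$, its crest vector is $v-(w+\sigma v)/N$.

\section{Preliminaries and notation}\label{sec:prel}

\subsection{Parameters}
We fix $s\ge2$ and $\varrho>0$. Constants $C,c>0$ depend only on these numbers and on fixed cut-off functions, and may change from line to line. We write $a\lesssim_Nb$ for $a\le N^Cb$, and $a\approx_Nb$ when $a,b>0$ and $a\lesssim_Nb\lesssim_Na$.

Let $m_0$ be a large integer. The parameters of stage $n$,
\[A_{n+1},\qquad N_{n,1},\qquad N_{n,2},\qquad N_{n,3}=:K_n,\]
are the numbers $2^{m!}$ with $m=m_0+4n+i$, $i=0,1,2,3$, in this order. We use them for $n\ge-2$. For large $m_0$ they have two properties, which we use without comment.
\begin{itemize}[leftmargin=*]
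\item Each parameter exceeds any fixed power of the preceding one.
\item The logarithm of a parameter is smaller than any fixed positive power of each of the thirty parameters preceding it.
\end{itemize}
We set $\Lambda_n=2^{\lfloor\sqrt{A_n}\rfloor}$ and $T_0=K_{-1}$. The number $\eta$ is chosen last.

\subsection{Gevrey calculus}
We measure tensors in the Hilbert--Schmidt norm and set $[f]_m=|\nabla^mf|/m!^{\vs}$, where $\vs=s+1$. Then $[fg]_m\le\sum_a[f]_a[g]_{m-a}$. A multinomial coefficient with $k$ positive parts satisfies
\begin{equation}\label{eq:multi}
\binom{m}{a_1,\dots,a_k}\ge k!\qquad\text{and}\qquad \binom{m}{a_1,\dots,a_k}\ge2^{m-\max a_i}.
\end{equation}
If $|\nabla^k\mathcal G|\le L\,C^kk!^{\vs-1}$, the Fa\`a di Bruno formula and the first bound give, for $m\ge1$,
\begin{equation}\label{eq:faa}
[\mathcal G(f)]_m\le L\sum_{k\ge1}C^k\sum_{\substack{a_1+\dots+a_k=m\\ a_i\ge1}}\binom{m}{a_1,\dots,a_k}^{-1}\prod_{i}[f]_{a_i}.
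\end{equation}
This applies to all the nonlinearities in \eqref{eq:N}.

\begin{lemma}\label{lem:flow}
Assume \eqref{eq:xi} and let $s=s_0+1$. There is $\varrho>0$ such that, almost surely, $t\mapsto\Phi_t-\id$ is H\"older continuous of exponent $2/5$ for the norm $\|\cdot\|_{s,\varrho}$ on some interval $[0,\tau_0]$ with $\tau_0>0$.
\end{lemma}

\subsection{Phases as independent variables}
Let $k_1,\dots,k_6\in\mathbb Z^2$ and $x=(y,\phi_1,\dots,\phi_6)\in\T^8$. From now on $\nabla$ is the full gradient on $\T^8$, and
\[D=\nabla_y+\sum_jk_j\partial_{\phi_j}\]
is the gradient along the leaves $\{\phi_j-k_j\cdot y=\text{const}\}$. Each leaf is a copy of $\T^2$, and the physical one is $\phi_j=k_j\cdot y$. A function on $\T^8$ with zero mean on every leaf gives one initial vorticity per leaf. The corresponding solutions assemble into a smooth solution of \eqref{eq:N} on $\T^8$, with the integral condition holding on every leaf. We write
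\[f=(Y-y,\ DY,\ \varpi,\ \dot Y,\ D\dot Y).\]
The next estimate says that Gevrey bounds up to a high enough order extend to all orders. It is uniform in the $k_j$, and it also holds with fewer phases.

\begin{proposition}\label{prop:gev}
Let $L\ge\max(T,2)$, $0<r<1$ and $M\ge L^C+C\log(1/r)$. Suppose that a smooth solution on $[0,T]$ satisfies $|f|\le L$ and $[f]_m\le r^{-m}$ for $1\le m<M$, and that $[\varpi(0)]_m\le r^{-m}$ for all $m\ge1$. Then $[f]_m\le(2M/r)^m$ for all $m\ge1$.
\end{proposition}

\section{The amplitude equations}\label{sec:ode}

\subsection{Frames and waves}
A \emph{frame} on $[0,T]$ is a continuous pair $(w,v)$ of vectors with $\det(w,v)=1$. Let $\Pi(t,t')$ be the propagator of \eqref{eq:amp}. We call $\alpha=(\alpha_1,\alpha_2)=\Pi(t,0)(0,1)$ the \emph{unit solution}.

\begin{definition}
A frame is $Q$-regular if $T$, $|v|$, $|w|$ and the $C^{1/3}$ seminorms of $v,w$ are at most $Q$, and
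\begin{equation}\label{eq:dom}
\|\Pi(t,t')\|\le Q\,|\alpha(t)|/|\alpha(t')|\qquad(t'\le t).
\end{equation}
\end{definition}

Then $|v|\ge1/Q$, and $|\alpha(t')|\le Q|\alpha(t)|$ because $\det\Pi=1$. We use three elementary facts.
\begin{enumerate}[(i),leftmargin=*]
\item The constants in \eqref{eq:dom} multiply when intervals are concatenated. On an interval where $\|\Pi\|\le Q$, \eqref{eq:dom} holds with constant $Q^2$.
\item If a $Q$-regular frame is changed uniformly by $\delta\le Q^{-C}$, then $\alpha$ changes by at most $\delta Q^C|\alpha|$, and \eqref{eq:dom} holds with $2Q$. This follows from Duhamel's formula and \eqref{eq:dom}.
\item Suppose that on an interval of length at most $Q$ we have $|v|\ge1/Q$, $\alpha_1>0$, $|\alpha_2|\le Q\alpha_1$, and $\alpha_1(t')\le Q\alpha_1(t)$ for $t'\le t$. Then \eqref{eq:dom} holds there with $Q^C$, since $\alpha_1\int_{t'}^t|v|^{-2}\alpha_1^{-2}$ is the first component of a second solution.
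\end{enumerate}

A \emph{wave} is a frame together with a \emph{seed} $a>0$, and its amplitude is $(\sigma,\Omega)=a\alpha$. Its \emph{successor with threshold $N$} is the frame
\begin{equation}\label{eq:succ}
w^+=w+\sigma v,\qquad v^+=Vv-w/N,\qquad V=1-\sigma/N .
\end{equation}
We denote the unit solution of the successor by $(\rho,\beta)$ and its propagator by $\Pi^+$.

In the next three lemmas the wave is $Q$-regular, $a|\alpha|\le QN$, and $N$ exceeds a large power of $Q$. We write $o(1)$ for $O(N^{-c})$. The successor is then bounded by $N^2$ in $C^{1/3}$. Since $\det(v^+,v)=-1/N$, we also have
\begin{equation}\label{eq:vplus}
|v^+|\approx_Q|V|+1/N .
\end{equation}

\begin{lemma}[Away from the threshold]\label{lem:follow}
On an interval where $|V|\ge N^{-1/20}$ we have $\|\Pi^+(t,t')\|\le N|\alpha(t)|/|\alpha(t')|$. If the interval starts at $0$, then
\begin{equation}\label{eq:follow}
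|(\rho,\beta)-(\alpha_1/V,\alpha_2)|\le N^{-1/3}|\alpha| .
\end{equation}
In that case $|(\rho,\beta)|\approx_N|\alpha|$, and the successor is $N^C$-regular on the interval.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:follow}]
Suppose first that $v^+$ is replaced by $Vv$. Differentiation shows that the matrix
\[\mathcal M=\begin{pmatrix}V&0\\-\Omega/N&1/V\end{pmatrix}\]
maps solutions of the successor's system to solutions of \eqref{eq:amp}. Moreover $\mathcal M^{-1}\alpha=(\alpha_1/V,\alpha_2)$.

Restoring the term $w/N$ changes the coefficients by at most $Q^CN^{-17/20}$, and $\|\mathcal M^{\pm1}\|\le Q^CN^{1/20}$. Duhamel's formula and \eqref{eq:dom} give
\[\|\mathcal M(t)\Pi^+(t,t')\mathcal M(t')^{-1}-\Pi(t,t')\|\le Q^CN^{-3/4}|\alpha(t)|/|\alpha(t')| .\]
All the claims follow, because $\mathcal M(0)$ fixes $(0,1)$.
\end{proof}

We say that the wave is \emph{transversal} if
\begin{equation}\label{eq:trans}
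|\sigma|\ge N/2\quad\Longrightarrow\quad\sigma>0,\quad v_2\ge1/Q,\quad 1/Q\le\Omega/\sigma\le Q .
\end{equation}
Once such a wave has reached $N/2$, it satisfies $-\dot V\approx_Q1$ at all later times.

\begin{lemma}[Crossing the threshold]\label{lem:cross}
Let the wave be transversal, let $t_a$ be the first time at which $V=N^{-1/20}$, and put $\beta_a=\beta(t_a)$. Then $\beta_a\approx_QN/a$. For $t\ge t_a$, and as long as $V\ge-N^{-3/4}$,
\[\beta=(1+o(1))\beta_a,\qquad\rho\approx_Q\frac{\beta_a}{V_++1/N}.\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:cross}]
By \eqref{eq:follow} and \eqref{eq:trans}, $\beta_a\approx_QN/a$ and $\rho(t_a)\approx_Q\beta_aN^{1/20}$. While $|\beta-\beta_a|\le\beta_a/2$, we integrate $\dot\rho=\beta/|v^+|^2$ in the variable $V$ and use \eqref{eq:vplus}. This gives the formula for $\rho$. Consequently
\[|\beta-\beta_a|\le\int|v^+|\rho\,\dd t\lesssim_Q\beta_a\int_{-N^{-3/4}}^{N^{-1/20}}\frac{|V|+1/N}{V_++1/N}\,\dd V\lesssim_Q\beta_aN^{-1/20},\]
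which closes the argument.
\end{proof}

\subsection{Amplification at a peak}
A frame is \emph{peaked} if there are times $t_b<t_h$ with the following properties.
\begin{itemize}[leftmargin=*]
\item $[t_h-1/Q,t_h+1/Q]\subset[t_b,T]$ and $v_2(t_h)\le-1/Q$.
\item On $[t_b,T]$, the quantities $\alpha_1$, $|\alpha|$ and $|\alpha(t_b)|$ are positive and within a factor $Q$ of each other.
\item On $[t_b,T]$, the ratio $\alpha_2/\alpha_1$ has the sign of $t_h-t$ and modulus at least $|t-t_h|/Q$.
\end{itemize}
Let a subscript $h$ denote the value at $t_h$, and define
\[\Gamma=\frac{2v_{1,h}}{|v_{2,h}|},\qquad z=\Big(\frac{|v_{2,h}|N}{2}\Big)^{1/2}(t-t_h),\qquad d=|v_h|^2(N-\sigma)-v_h\cdot w_h .\]
The wave is \emph{resonant} if $\Gamma>10^4$ and $|d_h|\le\Gamma/100$. The time interval $|z|\le\sqrt\Gamma/3$ is the \emph{core}. Note that $\Gamma$ and the core do not depend on the seed.

\begin{lemma}[Amplification]\label{lem:peak}
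Let the frame be peaked, and assume $|\sigma|<N/2$ on $[0,t_b]$. Then the successor is $N^C$-regular. If the wave is not resonant, $|(\rho,\beta)|\approx_N|\alpha|$ on $[0,T]$. If it is resonant, the following hold.
\begin{enumerate}[(a),leftmargin=*]
\item Up to the beginning of the core, $|(\rho,\beta)|\approx_N|\alpha|$.
\item In the core, $\rho$ is positive and increasing, $\beta/\rho\approx_N1$ and $v_2^+\approx_N1$.
\item Across the core, $\rho$ grows by a factor of at most $N^{C\sqrt\Gamma}$. If $|d_h|\le1$, the factor is at least $N^{-C}e^{c\sqrt\Gamma}$.
\item After the core, $|(\rho,\beta)|$ changes by a factor of at most $N^C$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:peak}]
The set $J=\{|V|\le N^{-1/20}\}$ lies in $[t_b,T]$ and has at most two components. Lemma \ref{lem:follow} covers the times before $J$. On the later components of the complement of $J$ it gives $\|\Pi^+\|\le N^2$. On $J$ we use that every solution of a system $\dot\rho=\beta/m$, $\dot\beta=q\rho$ satisfies, for any positive Lipschitz function $\kappa$,
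\begin{equation}\label{eq:energy}
\Big|\frac{\dd}{\dd t}\log\Big(\rho^2+\frac{\beta^2}{\kappa^2}\Big)\Big|\le\Big|\frac\kappa m+\frac q\kappa\Big|+2\frac{|\dot\kappa|}{\kappa}.
\end{equation}

\textsl{Step 1: Fast crossings.} Suppose that $|\dot V|\ge N^{-1/80}$ on $J$. Take $\kappa=(|V|+1/N)^{3/2}$. By \eqref{eq:vplus}, the first term on the right of \eqref{eq:energy} has integral at most $Q^CN^{-1/40+1/80}\le1$. The second has integral at most $C\log N$. Hence $\|\Pi^+\|\le N^C$ on $J$. The wave is not resonant in this case, since resonance forces $t_h\in J$.

\textsl{Step 2: The equation near the peak.} In the remaining case $\sigma\approx_QN$ and $|\dot V|\approx_Q|t-t_h|$ on $[t_b,T]$. Therefore $|V_h|\lesssim_QN^{-1/40}$, and the convex hull $J'$ of $J$ lies within $Q^CN^{-1/80}$ of $t_h$. Let $\iota=N^{-1/300}$. On $J'$, the quantities $v$, $w$ and $\sigma/N$ differ from $v_h$, $w_h$ and $1$ by much less than $\iota Q^{-C}$.

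With $\hat v=v/|v|$, the identity $\det(w,v)=1$ gives
\[N|v|v^+=\big(|v|^2(N-\sigma)-v\cdot w\big)\hat v+\hat v^\perp .\]
Denote $z$-derivatives by primes, and let $b$ be the constant multiple of $\beta$ defined by $b=m\rho'$, where $m=N^2|v_h|^2|v^+|^2$. The system becomes $\rho'=b/m$, $b'=q\rho$, where $q$ is a positive multiple of $v_2^+$ and
\begin{equation}\label{eq:model}
m=(1+d^2)(1+O(\iota)),\qquad q=\Gamma-2d+O(\iota)(1+|d|),\qquad d'=2z(1+O(\iota)).
\end{equation}
The last relation comes from $\dot\Omega=v_2\sigma$ and $\Omega_h=0$.

Apply \eqref{eq:energy} in the variable $z$ with $\kappa^2=(1+d^2)(1+|\Gamma-2d|)$. The total variation of $\log\kappa$ is at most $C\log N$. Since $|\Gamma|\le Q^C$,
\[\Big|\frac\kappa m+\frac q\kappa\Big|\le\frac{C}{\sqrt{1+|d|}}+\frac{C\sqrt{\Gamma_+}}{1+|d|},\qquad\int_{J'}\frac{\dd z}{\sqrt{1+|d|}}\le C\log N .\]
For the integral we used $|d'|\ge\sqrt{d-d_h}$.

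The second term in the first bound is controlled by the first term if $\Gamma\le10^4$, and also wherever $|d|\ge\Gamma/200$. If $\Gamma>10^4$ and $d_h<-\Gamma/100$, then $|d'|\ge c\sqrt\Gamma$ on the remaining set, which contributes $C\log\Gamma$. Thus $\|\Pi^+\|\le N^C$ on $J'$ if the wave is not resonant. If it is resonant, the same bound holds on each side of the core. This proves (a), (d) and the upper bound in (c).

\textsl{Step 3: The resonant case.} At the left end of $J'$ we have $\alpha_2/|\alpha|\ge Q^{-C}N^{-1/40}$. So \eqref{eq:follow} gives $\rho>0$ and $\dot\rho/\rho=(1+o(1))|\dot V|/V$. In terms of $p=b/\rho$, which solves $p'=q-p^2/m$, this reads $p=(2+o(1))|z|(z^2+d_h)$.

Let $p_0=\frac32|z|(z^2+d_h)$. If $p=p_0$ at some $z\le-\sqrt\Gamma/3$, then \eqref{eq:model} gives
\[p'-p_0'\ge\Gamma+\tfrac14z^2-\tfrac12d_h-O(\iota)z^2>0 .\]
Hence $p>p_0$ and $\rho>0$ up to the beginning of the core. In the core $q\ge\Gamma/2$, so $p$ stays between $1$ and $N^C$. This proves (b).

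If $|d_h|\le1$, then $1/2\le m\le6$ for $|z|\le1$. On that interval $(\rho+b/\sqrt\Gamma)'\ge c\sqrt\Gamma\,(\rho+b/\sqrt\Gamma)$, which completes (c). Regularity of the successor follows from (i) and (iii).
\end{proof}

\subsection{One stage of the cascade}
In this subsection $N_0,A,N_1,N_2,N_3,A',N_1'$ are the consecutive parameters $K_{n-1}$, $A_{n+1}$, $N_{n,1}$, $N_{n,2}$, $N_{n,3}$, $A_{n+2}$, $N_{n+1,1}$. The constant $C_*$ is fixed at the end of the next proof.

\begin{definition}
A family of at most $N_0^4$ waves on $[0,T']$ with a common seed $a$ is \emph{ripe} for stage $n$ if the following holds with $Q=N_0^{C_*}$. Every wave is $Q$-regular, satisfies $a|\alpha|\le QN_1$, and is transversal for $N=N_1$. At least one wave has $\sigma(T')\ge2N_1$.
\end{definition}

We call these the \emph{first} waves. Let $\delta=A^{-9/4}$ and
\[\cC_2=(1+\delta)^{\mathbb Z}\cap[A^{-1},A],\qquad\cC_3=(1+N_3^{-2})^{\mathbb Z}\cap[N_2^{-1/2},N_2^{1/2}] .\]
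\begin{itemize}[leftmargin=*]
\item The \emph{second} waves are the successors of the first waves with threshold $N_1$, with all the seeds $c_2\,aN_2/N_1^2$, $c_2\in\cC_2$.
\item The \emph{third} waves are the successors of the second waves with threshold $N_2$, with all the seeds $c_3\,aN_3/N_2$, $c_3\in\cC_3$.
\item The \emph{fourth} waves are the successors of the third waves with threshold $N_3$, with the seed $e^{-\sA}a$. Here $\sA$ is an integer in $[A,2A)$.
\end{itemize}
Superscripts indicate the generation.

\begin{proposition}\label{prop:stage}
Given a ripe family, there is $T\in(0,T')$ such that the following hold on $[0,T]$.
\begin{enumerate}[(a),leftmargin=*]
\item The first, second and third frames are $N_2^C$-regular, and $|\alpha^{(3)}|\approx_{N_2}|\alpha^{(2)}|\approx_{N_2}|\alpha^{(1)}|$. The amplitudes are at most $N_2^2$ for first and second waves, and at most $N_2^CN_3$ for third waves. Some third wave reaches $\sigma\ge N_3/2$.
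\item For all but at most $A^{2/3}$ values of $\sA$, the fourth waves are ripe for stage $n+1$ on a subinterval $[0,T'']$. They remain ripe if their frames are replaced by frames within $1/A'$ of them and bounded by $N_3^2$ in $C^{1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:stage}]
\textsl{Step 1: The second waves.} For each first wave that reaches $N_1$, at a time $t_0$, put
\[t_1=t_0-\frac{w_2}{\dot\sigma\,v_2}(t_0),\qquad\text{so that}\qquad|t_1-t_0|\lesssim_{N_0}1/N_1 .\]
Define $T=\min t_1-\delta/N_1$ and $T^+=\min t_1-\delta/(2N_1)$. The earliest $t_0$ precedes $T'$ by at least $N_0^{-C}$, and hence so does $T^+$. Thus a first wave with $V\le N_1^{-1/20}$ at some time in $[0,T^+]$ does reach $N_1$. It also has $V\ge-N_1^{-3/4}$ on $[0,T^+]$.

Lemmas \ref{lem:follow} and \ref{lem:cross}, with (i) and (iii), show that on $[0,T^+]$ the second frames are $N_1^C$-regular and $|\alpha^{(2)}|\approx_{N_1}|\alpha^{(1)}|$. They also show that $|\sigma^{(2)}|\ge N_2/2$ is possible only when
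\[\zeta:=N_1(t_1-t)\in[\delta/2,A^C].\]
For $\zeta$ in this range, H\"older continuity gives
\[N_1v^{(2)}=-\dot\sigma^{(1)}(t_0)(t-t_0)\,v^{(1)}(t_0)-w^{(1)}(t_0)+O(N_1^{-1/4}).\]
The vertical component of the main term vanishes at $t_1$. Together with Lemma \ref{lem:cross} this yields
\begin{equation}\label{eq:second}
N_1v^{(2)}_2\approx_{N_0}\zeta,\qquad N_1|v^{(2)}|\approx_{N_0}1+\zeta,\qquad
\sigma^{(2)}\approx_{N_0}\frac{c_2N_2}{1+\zeta},\qquad\frac{\dot\sigma^{(2)}}{\sigma^{(2)}}\approx_{N_0}\frac{N_1}{1+\zeta}.
\end{equation}
In particular the second waves are transversal for $N=N_2$, with $Q=N_1^C$.

\textsl{Step 2: The third waves.} Fix a second wave. Now $V=1-\sigma^{(2)}/N_2$ and $(\rho,\beta)=\alpha^{(3)}$. As long as $V\ge N_2^{-1/20}$, Lemma \ref{lem:follow} applies and gives $|\sigma^{(3)}|<N_3/2$ for every $c_3$. If this lasts until $T$, we call the third frame \emph{idle}.

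Otherwise $V$ vanishes at a time $t_c\le T+N_2^{-1/30}$, and Lemma \ref{lem:cross} applies until $V=-N_2^{-3/4}$. Let $\rho_1\approx_{N_1}\beta_aN_2$ be the value of $\rho$ at that moment. Afterwards
\[v^{(3)}=V\big(v^{(2)}+O(N_2^{-1/5})\big),\qquad v^{(3)}_2<0,\]
so $\beta$ decreases as long as $\rho>0$.

We claim that $\rho=(1+o(1))\rho_1$ from then until $T^+$. Assume that $\rho_1/2\le\rho\le2\rho_1$. Since $\beta\le2\beta_a$, the increase of $\rho$ is at most $N_1^C\beta_aN_2^{3/4}=o(1)\rho_1$. For the decrease, \eqref{eq:second} gives
\[|V|\ge A^{-C}N_1(t-t_c),\qquad -\beta\le A^C\rho_1|V|(t-t_c)/N_1,\qquad|v^{(3)}|\ge A^{-C}|V|/N_1 .\]
Hence $-\dot\rho\le A^C\rho_1$, during a time at most $A^C/N_1$. The claim follows.

Integrating $\dot\beta=v_2^{(3)}\rho$, we find that $\beta$ has exactly one zero $t_h$, and that $t_h-t_c\approx_{N_1}N_2^{-1/2}$. So the third frame is $N_2^C$-regular by (iii), and it is peaked on $[0,T^+]$ with $Q=N_2^C$ and $t_b=t_a$. Since $\beta_a\approx_{N_1}1/a$, we have $\sigma^{(3)}(t_h)\approx_{N_1}c_3N_3$. Consecutive values of $c_3$ change $d_h$ by less than $1$ near $d_h=0$. Therefore some $c_3\in\cC_3$ gives $|d_h|\le1$.

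Let $\zeta_c$ be the value of $\zeta$ at $t_c$. Using $\det(v^{(2)},v^{(1)})=-1/N_1$, we compute
\begin{equation}\label{eq:Gamma}
\Gamma=-\frac{2v_1^{(2)}}{v_2^{(2)}}(t_c)+o(1)=\frac{2}{N_1v_2^{(2)}v_2^{(1)}}(t_c)+O(N_0^C),
\qquad \frac{2}{N_1v_2^{(2)}v_2^{(1)}}(t_c)\approx_{N_0}\frac1{\zeta_c}.
\end{equation}
By \eqref{eq:second}, the values $\zeta_c\le1$ that come from one first wave and consecutive $c_2$ have spacing $\approx_{N_0}\delta$. This has two consequences.
\begin{itemize}[leftmargin=*]
\item The first wave with the smallest $t_1$ has a descendant with $2\delta\le\zeta_c\le N_0^C\delta$. For this third frame $\sqrt\Gamma\ge A^{1.1}$, and the core ends before $T$.
\item At most $A^{1/3}$ third frames in the whole family have $\Gamma\ge A^{39/20}$.
\end{itemize}
The first of these completes the proof of (a).

\textsl{Step 3: The fourth waves.} They are $N_3^C$-regular, by Lemma \ref{lem:follow} for idle third frames and by Lemma \ref{lem:peak} for the others. Their amplitude is at most $N_3^Ce^{-\sA}\le1$, except during and after the core of a resonant third wave.

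Consider a third frame that has resonant seeds and whose core starts before $T$. Let $E$ be the maximum over these seeds of $\log(a\alpha_1^{(4)})$, evaluated at the end of the core or at $T$, whichever comes first. The numbers $E$ do not depend on $\sA$. By Lemma \ref{lem:peak}(c), one of them exceeds $3A$, and $E\le A/2$ whenever $\Gamma<A^{39/20}$. So for all but at most $A^{1/3}(2A^{1/4}+1)\le A^{2/3}$ values of $\sA$ we have
\[|E-\sA|>A^{1/4}\qquad\text{for every third frame.}\]

Fix such an $\sA$. If $E<\sA$, the fourth waves of that frame have amplitude at most $N_3^Ce^{-A^{1/4}}\le1$ on all of $[0,T]$. If $E>\sA$, one of them reaches $3N_1'$ before the core ends and before $T$.

Let $T''$ be the first time at which some fourth wave has $\sigma=3N_1'$. On $[0,T'']$, every fourth wave with amplitude larger than $1$ is inside its core. By Lemma \ref{lem:peak}(b), it satisfies the conclusions of \eqref{eq:trans} with $Q=N_3^C$, and its amplitude is at most $N_3^CN_1'$. There are at most $N_0^4|\cC_2||\cC_3|\le N_3^4$ fourth waves.

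The exponents of $N_3$ obtained here do not depend on $C_*$, because all earlier powers are absorbed by $N_3$. We take $C_*$ larger than all of them. Stability under perturbation follows from (ii).
\end{proof}

\section{Construction of the solutions}\label{sec:pde}

\subsection{The initial data}
Let $\theta_0(y_2)$ be a Gevrey function of order $2$ equal to $-y_2$ for $|y_2|\le1$. Let $\chi$ be a radial Gevrey cut-off of order $2$, in one or two variables, equal to $1$ on $|x|\le1/2$ and supported in $|x|\le1$. Put $\chi_l=\chi(4^l\,\cdot)$. The support of $\chi_{l+1}$ lies in the interior of $\{\chi_l=1\}$.

\textsl{Frequencies.} Order the waves $(n,i)$, $n\ge1$, $i=1,2,3$, lexicographically. The first has $P=0$, and the wave following $(n,i)$ has parameter $P_{n,i}-1/N_{n,i}$. We set
\[\lambda_{n,i}=\Lambda_n^{2^{i-1}},\qquad\nu_{n,i}=(1,-P_{n,i}),\qquad k_{n,i}=\lambda_{n,i}\nu_{n,i}\in\mathbb Z^2 .\]

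\textsl{Amplitudes.} Given integers $\sA_n\in[A_n,2A_n)$ for $n\ge2$, let $a_1=e^{-T_0/2}$ and $a_n=e^{-\sA_n}a_{n-1}$. Let $a_{n,1},a_{n,2},a_{n,3}$ be $a_n$, $a_nN_{n,2}/N_{n,1}^2$ and $a_nN_{n,3}/N_{n,2}$. Let $\cC_{n,1}=\{1\}$, and let $\cC_{n,2},\cC_{n,3}$ be the sets of the previous section. We call their elements \emph{labels}.

\textsl{Profiles.} For each wave choose points $\phi_c\in(1,2)$, one for each label, at mutual distance at least $3K_n^{-3}$. Define
\[h_{n,i}(\phi)=a_{n,i}\sum_c c\,\big[\chi(K_n^3(\phi-\phi_c))-\chi(K_n^3(\phi+\phi_c))\big],\qquad
\psi^l_{n,i}(\phi)=\sum_c\chi_l(K_n^3(\phi-\phi_c)).\]
Near $\phi_c$ the profile $h_{n,i}$ has a \emph{plateau} of height $c\,a_{n,i}$. Let $H_{n,i}$ be its primitive with zero mean.

\textsl{Balls.} Stage $n$ is supported in disjoint balls of radius $\ell_n=\Lambda_{n-1}^{-1/1000}$. Stages $1$ and $2$ have one ball each, centred at $0$. For $n\ge3$ we choose one ball for each ball of stage $n-1$ and each choice of labels of stage $n-2$. It must lie in the part of the old ball where $\chi_3((y-y_{\rm old})/\ell_{n-1})=1$. On it, the three phases $k_{n-2,j}\cdot y$ must lie on the chosen plateaus, in the sets $\{\psi^6_{n-2,j}=1\}$.

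Such a ball exists. A horizontal displacement of at most $2\pi/\lambda_{n-2,j}$ adjusts the $j$-th phase and moves the earlier ones by much less than the width of a plateau. Moreover $1/\lambda_{n-2,1}$ is much smaller than $\ell_{n-1}$, and $\ell_n\lambda_{n-2,3}$ is much smaller than that width.

\textsl{The vorticity.} Summing over the centres $y_*$ of the balls of stage $n$, we set
\[b_{n,i}=\sum_{y_*}\chi_i\Big(\frac{y-y_*}{\ell_n}\Big)\prod_{j=1}^3\psi^{i+3}_{n-1,j}(\phi_{n-1,j})\prod_{j<i}\psi^i_{n,j}(\phi_{n,j}),\]
where the first product is omitted if $n=1$. Finally, with $\phi_{n,i}=k_{n,i}\cdot y$,
\begin{equation}\label{eq:data}
\omega_0=\sum_{n\ge1}\sum_{i=1}^3\lambda_{n,i}^{-1}D_1\big(b_{n,i}H_{n,i}(\phi_{n,i})\big).
\end{equation}
For $n\ge2$, stage $n$ has $C^m$ norm at most $C_me^{-A_n}\Lambda_n^{4m+C}$, and $\log\Lambda_n\le\sqrt{A_n}$. So the series converges in $C^\infty$, uniformly in the $\sA_n$. Nothing in \eqref{eq:data} depends on $\Phi$.

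\subsection{The induction}
Fix an $\eta$-admissible $\Phi$. Let $Y^{(n)}$ and $f^{(n)}$ denote the solution whose data contain the stages up to $n$. Both $Y^{(0)}$ and $Y^{(-1)}$ denote the solution with zero initial vorticity.

When $\Phi=\id$ that solution is at rest. So for small $\eta$ it exists on $[0,T_0]$ and is as close to rest as we like, in $C^{A_1}$. Proposition \ref{prop:gev} with $M=A_1$ then gives $[f^{(0)}]_m\le\Lambda_{-1}^m$ for all $m\ge1$.

At step $n\ge1$ we number the waves of stages $n-1$ and $n$ from $1$ to $6$, and we treat their phases as independent variables. All older phases take their physical values. If $n=1$, waves $1,2,3$ are absent. Let $\E_j$ be the average over $\phi_{j+1},\dots,\phi_6$, and put
\[\Delta_j=\E_j-\E_{j-1},\qquad f_j=\E_jf,\qquad\by_j=\E_j(Y,DY,D\dot Y).\]
Let $S_j$ be the support of $b_j$, which is a set in the variables $(y,\phi_1,\dots,\phi_{j-1})$. A point is \emph{flat up to level $j$} if $y$ is in a ball of stage $n$ and, for each $i\le j$, the function $b_i$ equals $1$ and $\phi_i$ is on a plateau near that point. Points of $S_{j+1}$ that lie over a ball of stage $n$ are flat up to level $j$.

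To each centre $y_*$ and each choice of labels $c_1,\dots,c_6$ we attach \emph{reference} quantities:
\[\Psi=D\Phi_t(Y^{(n-2)}(t,y_*)),\qquad F_0=DY^{(n-2)}(t,y_*),\qquad F_j=F_{j-1}(I+\sigma_j\nu_j^\perp\otimes\nu_j).\]
Here $\sigma_j$ is the amplitude of the wave with frame $(\Psi F_{j-1}(1,0),\Psi F_{j-1}\nu_j^\perp)$ and with seed equal to the height of the plateau $c_j$ of $h_j$. Each of these frames is the successor of the previous wave in the sense of \eqref{eq:succ}. We put $\by_j^*=(Y^{(n-2)}(t,y_*),F_j,\dot F_j)$. The statement to be proved by induction is the following.

\begin{enumerate}[(H1),leftmargin=*]
\item The reference waves numbered $4$ are ripe for stage $n$, on a subinterval of $[0,T_{n-1}]$. Let $T_n$ be the time given by Proposition \ref{prop:stage}.
\item The solution exists on $[0,T_n]$, with $|f^{(n)}|\le K_n^2$ and $[f^{(n)}]_m\le\Lambda_{n-1}^m$ for $m\ge1$.
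\item $|\E_3f^{(n)}-f^{(n-1)}|\le\Lambda_n^{-1/6}$ on $[0,T_n]$.
\item At points which are flat up to level $j$, where $0\le j\le6$, we have $|\by_j-\by_j^*|\le\ell_n^{1/3}$ on $[0,T_n]$.
\end{enumerate}

\begin{proposition}\label{prop:ind}
Statements \textup{(H1)--(H4)} hold for $n=1$. If they hold up to $n-1$, then they hold for $n$, for all but at most $A_n^{2/3}$ values of $\sA_n$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:ind}]
\textsl{Step 1: The reference waves.} For $n=1$ and small $\eta$, the only frame is close to $((1,0),(0,1))$. Its unit solution is close to $(\sinh t,\cosh t)$ on $[0,T_0]$. The amplitude reaches $3N_{1,1}$ before $T_0$, so (H1) holds.

Let $n\ge2$. By (H3) and (H4) for $n-1$, the triple $\by_0^*$ at a new centre is within $2\ell_{n-1}^{1/3}$ of the triple $\by_3^*$ of the previous step, for the labels attached to that centre. We now apply fact (ii) of Section \ref{sec:ode} three times. The new reference quantities at levels $1,2,3$ are within $\ell_{n-1}^{1/4}$ of the old ones at levels $4,5,6$, and their unit solutions are comparable. The new frames numbered $4$ are within $\ell_{n-1}^{1/4}$ of the fourth frames of stage $n-1$. Proposition \ref{prop:stage}(b) gives (H1), unless $\sA_n$ is one of its exceptional values.

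\textsl{Step 2: Norms and bootstrap assumptions.} Write $f=f^{(n)}$, $f'=f^{(n-1)}$, $f''=f^{(n-2)}$. In this proof a prime marks any quantity built from $f'$. We set
\[M=A_{n+2},\qquad R=\Lambda_{n-1},\qquad\Lambda=\Lambda_n,\qquad\ell=\ell_n,\qquad r=\ell^2 .\]
The letters $L$ and $L_0$ stand for varying fixed powers of $K_n$ and of $K_{n-2}$. In the chain
\begin{equation}\label{eq:chain}
L,\quad M,\quad\Lambda_{n-2},\quad R,\quad e^{L_0+A_{n-1}},\quad\Lambda,\quad e^{L+A_n},\quad e^M
\end{equation}
each term exceeds any fixed power of the previous one. In the present variables, (H2) gives $[f']_m,[f'']_m\le\Lambda_{n-2}^{6m}$.

At each point $x$ we use the norm
\[|F|_x=\sum_{m=0}^{2M}r^{m+(m-M)_+}[F]_m(x),\]
and we write $|F|_x^\circ$ for the same sum without the term $m=0$. The weights are submultiplicative, so this is an algebra norm. By \eqref{eq:faa}, the nonlinearities are Lipschitz for it, with constant $L$, on functions satisfying (B1) below.

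On $S_j$ there is a reference triple $\by_{j-1}^*$ and a reference frame for wave $j$. For $j\le3$ we take those of step $n-1$, and for $j\ge4$ those of step $n$. Let $W(t)$ be $a|\alpha(t)|$ for the first reference wave of the same stage, where $a=a_{n-1}$ or $a_n$. By Proposition \ref{prop:stage}(a), the unit solution of wave $j$ has size $\approx_{K_n}W/a$. Moreover $W\le L$, and $W\ge e^{-4A_{n-1}}$ for $j\le3$, while $W\ge e^{-4A_n}$ for $j\ge4$.

We assume that on some interval $[0,T]\subset[0,T_n]$:
\begin{enumerate}[(B1),leftmargin=*]
\item $|f|\le K_n^3$ and $|f|_x^\circ\le M^{-2}$ at every point;
\item $|f_0-f''|\le1/M$ everywhere, and $|\by_{j-1}-\by^*_{j-1}|\le1/M$ on $S_j$.
\end{enumerate}
By induction and Step 1, $f'$ satisfies these bounds for $j\le4$, with much smaller right-hand sides. At $t=0$ we have $|f-f'|_x\le r^{-C}a_n\le M^{-3}$, by \eqref{eq:ell} with $Y=y$ and Sobolev's inequality. The reference terms of stage $n$ are equally small at $t=0$. So (B1) and (B2) hold strictly at $t=0$. Under (B1) the solution cannot break down. It therefore suffices to improve both assumptions.

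Proposition \ref{prop:gev} and (B1) give $[f]_m\le(2M/r)^m\le R^m$ for all $m\ge1$. We use this for $m=2M+1$ to control the top term of $|\nabla F|_x$. For any component or average $F$ of $f$, $f'$ or $f-f'$,
\begin{equation}\label{eq:rule}
|\nabla F|_x\le r^{-2}(2M)^{\vs}|F|_x+r^{M/2}.
\end{equation}
The last term is smaller than $\Lambda^{-10}e^{-M}$.

\textsl{Step 3: The equation of each level.} Define
\[\zeta_j=\lambda_j\partial_{\phi_j}\Delta_jY,\qquad\Omega_j=\Delta_j\varpi,\qquad U_j=(\zeta_j,\dot\zeta_j,\Omega_j),\qquad\|U_j\|_x=\sup_{\phi_j}|U_j|_x .\]
Then $D\Delta_jY=\zeta_j\otimes\nu_j+D_{<j}\Delta_jY$, where $D_{<j}=\nabla_y+\sum_{i<j}k_i\partial_{\phi_i}$. Put $\lambda_0=1$ and $\gamma_j=r^{-4}\lambda_{j-1}/\lambda_j$. By \eqref{eq:rule},
\begin{equation}\label{eq:small}
|\Delta_jY|_x+|\Delta_j\dot Y|_x+|D_{<j}\Delta_jY|_x+|D_{<j}\Delta_j\dot Y|_x\le\gamma_j\big(\|U_j\|_x+e^{-M}\big).
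\end{equation}
We have $L\gamma_j\le R^{-1/2}$ for all $j$, and $L\gamma_j\le\Lambda^{-1/2}$ for $j\ge4$. In particular (B1) implies $\|U_j\|_x\le L$.

Let $\cN_j=\cN(\E_jY,\E_j\varpi)$. Expanding in $\Delta_jY$ and $\Omega_j$, we write $\cN_j=\cN_{j-1}+\cL_jU_j+\cR_j$, with
\[\cL_jU=\Big(\tfrac{\dd}{\dd t}\det(\zeta,\tilde v),\quad g(\dot\zeta,\tilde v)-g(\dot{\tilde v},\zeta)-\Omega,\quad\dot\Omega+(\nu_j^\perp\cdot D\theta_0)\,\mathsf e\cdot\zeta\Big).\]
Here $\tilde v=(D\E_{j-1}Y)\nu_j^\perp$, and $g,\mathsf e$ are evaluated at $\E_{j-1}Y$. The leading terms quadratic in $\zeta_j$ cancel, because $\det(\nu_j,\nu_j)=0$. Hence every term of $\cR_j$ contains one of the factors in \eqref{eq:small}, and
\begin{align}
|\cR_j|_x&\le L\gamma_j\big(\|U_j\|_x+e^{-M}\big),\label{eq:R}\\
|\cR_j-\cR_j'|_x&\le L\gamma_j\big(\|U_j-U_j'\|_x+\|U_j\|_x\,|f_{j-1}-f'_{j-1}|_x+e^{-M}\big).\label{eq:RR}
\end{align}
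The integrand $D\Phi_t(Y)\dot Y$ in \eqref{eq:N} has the same kind of expansion, with no linear term.

The coefficients of $\cL_j$ do not depend on $\phi_j$, and $U_j$ has zero mean in $\phi_j$. Applying $\E_0$ and $\Delta_j$ to the identity $\cN_6=0$ gives
\begin{equation}\label{eq:levels}
\cN_0=-\sum_{i=1}^6\E_0\cR_i,\qquad\cL_jU_j=-\sum_{i\ge j}\Delta_j\cR_i .
\end{equation}
Applying $\E_{j-1}$ to its first component gives $\det D\E_{j-1}Y=1+O(R^{-1/3})$. Therefore $|\tilde v|\ge1/L$ everywhere.

\textsl{Step 4: The size of each level.} Consider first a point $(y,\phi_1,\dots,\phi_{j-1})$ outside $S_j$. The supports are nested, so the data of all the levels $i\ge j$ vanish near the fibre over this point. Let $Z(t)$ be the supremum of $|U_i|_x$ over the fibre and over $i\ge j$. The first two components of $\cL_i$ determine $\dot\zeta_i$. So \eqref{eq:R} and \eqref{eq:levels} give $Z\le L\int_0^tZ+LR^{-1/2}Z+Le^{-M}$. By Gr\"onwall's lemma and \eqref{eq:chain},
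\begin{equation}\label{eq:off}
\|U_j\|_x\le e^{-M/2}\qquad\text{outside }S_j .
\end{equation}

On $S_j$ we have $\nu_j^\perp\cdot D\theta_0=-1$. Let $\cL_j^*$ be the operator obtained by replacing $\by_{j-1}$ by $\by^*_{j-1}$. Its coefficients are locally independent of $x$, and $v=\Psi\tilde v$ satisfies $g(\tilde v,\tilde v)=|v|^2$ and $\mathsf e\cdot\tilde v=v_2$.

To solve $\cL_j^*U=G$ with $\zeta(0)=0$, write $\zeta=\sigma\tilde v+\sigma^\perp\tilde v^\perp$. The first equation gives $\sigma^\perp$ by integration. The other two are \eqref{eq:amp} with a source term. Hence \eqref{eq:dom} yields
\begin{equation}\label{eq:lin}
|U(t)|_x\le L\,W(t)\Big(\frac{|\Omega(0)|_x}{a}+\sup_{t'\le t}\frac{|G(t')|_x}{W(t')}\Big).
\end{equation}

By (B1) and (B2), the coefficients of $\cL_j-\cL_j^*$ have norm at most $L/M$, so this difference can be absorbed in \eqref{eq:lin}. In \eqref{eq:levels}, the remainders from the same stage as $j$ carry the factor $R^{-1/2}$ and have the same weight $W$. They can be absorbed too, after taking the supremum over levels and points and using \eqref{eq:off}. When $j\le3$, the remainders from stage $n$ are at most $L\Lambda^{-1/2}\le\Lambda^{-1/3}W$. We conclude that
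\begin{equation}\label{eq:on}
\|U_j\|_x\le LW\qquad\text{on }S_j .
\end{equation}
The same argument gives \eqref{eq:off} and \eqref{eq:on} for $U_j'$, $j\le3$.

\textsl{Step 5: The old levels hardly move.} Let $\|\cdot\|_{(2)}$ be defined like $|\cdot|_x$, with each $[F]_m$ replaced by its $L^2(\T^2)$ norm. Set
\[D_0(t)=\sup_{t'\le t}\|f_0-f_0'\|_{(2)},\qquad D_j(t)=\sup_{t'\le t}\ \sup_{S_j}\frac{\|U_j-U'_j\|_x}{W}\quad(j=1,2,3).\]
In this step only, $D_j$ denotes these numbers. Sobolev's inequality and the proof of \eqref{eq:rule} give $|f_0-f_0'|_x\le r^{-5}D_0+e^{-M}$.

Subtracting the equations \eqref{eq:levels} for $f$ and $f'$, we get for $j\le3$
\[\cL_j'(U_j-U_j')=(\cL_j'-\cL_j)U_j-\sum_{j\le i\le3}\Delta_j(\cR_i-\cR_i')-\sum_{i\ge4}\Delta_j\cR_i ,\]
with zero initial data. By \eqref{eq:RR} and \eqref{eq:off}--\eqref{eq:on},
\[D_j\le L\Big(r^{-5}D_0+\sum_{1\le i<j}D_i+R^{-1/2}\sum_{i=1}^3D_i+\Lambda^{-1/3}\Big).\]
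This system is triangular up to a small term. Hence
\begin{equation}\label{eq:Dj}
D_1+D_2+D_3\le r^{-6}(D_0+\Lambda^{-1/3}).
\end{equation}

Now subtract the equations for the means. By \eqref{eq:R}, \eqref{eq:RR} and \eqref{eq:Dj},
\[\|\cN_0-\cN_0'\|_{(2)}\le R^{-1/3}D_0+\Lambda^{-2/5},\]
and the same bound holds for the error in the integral condition. Both $f_0$ and $f_0'$ are within $1/M$ of $f''$, and $|f''|\le L_0$. By (B1), the derivatives of the coefficients contribute at most $L_0/M$ in the weighted norms. So we can apply \eqref{eq:ell}, with the diffeomorphism $Y^{(n-2)}$, to each derivative of $\E_0(\dot Y-\dot Y')$, and absorb the commutators.

The remaining components of $f_0-f_0'$ are time integrals which vanish at $t=0$. We obtain
\[D_0(t)\le L_0\int_0^tD_0+R^{-1/4}D_0(t)+\Lambda^{-1/4}.\]
The rate here is $L_0$ and not $L$, which is essential. By \eqref{eq:chain}, $D_0\le\Lambda^{-1/5}$. Combining this with \eqref{eq:Dj} and \eqref{eq:off}, we get
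\begin{equation}\label{eq:old}
|f_j-f'_j|_x\le\Lambda^{-1/6}\qquad(0\le j\le3)
\end{equation}
at every point. This is (H3).

\textsl{Step 6: The leading order.} Let $y$ be in a ball of stage $n$, and use now the references of step $n$ at all six levels. By Step 1, the estimate \eqref{eq:lin} holds for them. The bound \eqref{eq:old}, (H3) for $n-1$, and the Gevrey bounds on $f'$ and $f''$ give $|\by_0-\by_0^*|_x\le\ell^{1/2}$.

On $S_j$, let $\alpha$ and $\tilde v$ belong to the reference frame of level $j$, and set
\[U_j^*=b_jh_j\,\big(\alpha_1\tilde v,\ \tfrac{\dd}{\dd t}(\alpha_1\tilde v),\ \alpha_2\big).\]
Then $\cL^*_jU_j^*=0$. By \eqref{eq:data}, the initial data of $U_j$ and $U_j^*$ differ by at most $R^{-1/2}a$. Using \eqref{eq:levels}, \eqref{eq:lin} and \eqref{eq:on}, we get
\[\|U_j-U_j^*\|_x\le LW\Big(\sup_{t'\le t}|\by_{j-1}-\by_{j-1}^*|_x+R^{-1/2}\Big).\]
At a point which is flat up to level $j$, the factor $b_jh_j$ is locally constant and equal to the reference seed. There $\zeta_j^*\otimes\nu_j=F_j-F_{j-1}$. So \eqref{eq:small} and induction on $j$ give
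\[\|U_j-U_j^*\|_x\le L\ell^{1/2}\ \text{ on }S_j,\qquad|\by_j-\by_j^*|_x\le L\ell^{1/2}\ \text{ at points flat up to level }j .\]
This proves (H4). Together with \eqref{eq:old}, it improves (B2).

Finally, write $f=f_3+\sum_{j\ge4}\Delta_jf$. For $j\ge4$, Proposition \ref{prop:stage}(a) gives $|U_j^*|\le N_{n,2}^CK_n$. The cut-offs vary on scales no smaller than $c\ell$, so $|U_j^*|^\circ_x\le Lr/\ell$. With \eqref{eq:small}, \eqref{eq:off} and \eqref{eq:old}, we obtain $|f|\le K_n^2$ and $|f|_x^\circ\le\ell^{1/4}$ everywhere. This improves (B1). Hence we may take $T=T_n$, and (H2) follows.
\end{proof}

\section{Proofs of the main statements}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:path}]
Let the $\sA_n$, $n\ge2$, be independent and uniformly distributed on the integers of $[A_n,2A_n)$. Let $\mu$ be the law of \eqref{eq:data}. It is carried by a continuous image of a product of finite sets, which is compact in $C^\infty$.

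Fix an $\eta$-admissible $\Phi$. By Proposition \ref{prop:ind}, statements (H1)--(H4) hold for every $n$, outside a set of probability at most $\sum_{n\ge2}A_n^{-1/3}$. This is less than $\varepsilon$ if $m_0$ is large.

Suppose that they hold for every $n$. By Proposition \ref{prop:stage}(a), at step $n$ there are a ball, a choice of labels and a time $t\le T_n$ such that $\sigma_6(t)\ge K_n/2$. Then $|F_6(t)|\ge K_nN_{n,2}^{-C}$. The ball contains a point whose six physical phases are on the chosen plateaus and which is flat up to level $6$; it is found in the same way as the centres. By (H4), the physical solution satisfies
\[\sup_{[0,T_n]\times\T^2}|DY^{(n)}|\ge K_n^{1/2},\qquad T_n\le T_0 .\]
The data of $Y^{(n)}$ converge to $\omega_0$ in $C^\infty$. If $T^*(\Phi,\omega_0,\theta_0)>T_0$, continuous dependence would make $DY^{(n)}$ bounded on $[0,T_0]$, uniformly for large $n$. This is a contradiction.
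\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $s$ and $\varrho$ from Lemma \ref{lem:flow}, and apply Theorem \ref{th:path} with $\varepsilon/2$. For $G\ge1$ put $\Phi^G_t=\Phi_{t/G}$. By Lemma \ref{lem:flow}, the smallest constant for which $\Phi^G$ satisfies \eqref{eq:adm} tends to $0$ almost surely as $G\to\infty$. Choose $G\ge T_0/T$ so large that $\Phi^G$ is $\eta$-admissible with probability at least $1-\varepsilon/2$.

The lifespan is lower semicontinuous, hence jointly measurable. By Fubini's theorem there is a deterministic $\omega_0$ such that
\[\mathbb P\big(T^*(\Phi^G,\omega_0,\theta_0)\le T_0\big)\ge1-\varepsilon .\]
If $(\tilde\omega,\tilde\theta)$ solves \eqref{eq:path} for $\Phi^G$, then $(G\tilde\omega(Gt),G^2\tilde\theta(Gt))$ solves it for $\Phi$. By \eqref{eq:life}, the data $(G\omega_0,G^2\theta_0)$ have $\tau_{max}\le T_0/G\le T$ with probability at least $1-\varepsilon$.
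\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that the stochastic Boussinesq equations of \cite{AB} develop singularities from smooth deterministic data, for every Gevrey transport noise. For such noise this answers in the negative the question of whether it prevents blow-up. The proof uses no property of Brownian motion beyond \eqref{eq:adm}. It therefore applies to any random flow of area-preserving maps that is H\"older continuous, with exponent larger than $1/3$, in a Gevrey norm. Some questions remain open.
\begin{itemize}[leftmargin=*]
\item Step $n$ uses $2A_{n+2}$ derivatives of the flow, with quantitative bounds. We do not know whether Theorem \ref{th:main} holds for every $C^\infty$ noise.
\item We obtain probability $1-\varepsilon$ with large data. It would be interesting to know whether some smooth datum blows up almost surely.
\item The set of data in Theorem \ref{th:path} is compact in $C^\infty$. We do not know whether blow-up occurs for an open set of smooth data on $\T^2$.
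\end{itemize}

\appendix
\section{The Gevrey estimates}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:gev}]
Let $r_0=r/M$. We regard the nonlinearities in \eqref{eq:N} as functions of $(y,f)$. Let $p_m$ and $p_m^\infty$ be the $L^2$ and $L^\infty$ norms of $r_0^m[(y,f)]_m$ on $\T^8$. By hypothesis, $p_m^\infty\le(C/M)^m$ for $1\le m<M$. For $M'\ge M-1$ let
\[H_{M'}=\sum_{M\le m\le M'}p_m .\]
We prove that $H_{M'}\le e^{-M}$ on $[0,T]$, by induction on $M'$. For $M'=M-1$ the sum is empty.

Apply $\nabla^m$ to \eqref{eq:N}, for $M\le m\le M'$. It commutes with $D$ and with averaging over the leaves. The terms linear in $\nabla^mf$ are $\mathcal E_Y\nabla^m\dot Y$, $\nabla^m\dot\varpi$, and terms bounded by $L^C|\nabla^m(Y-y,DY,\varpi)|$. The other terms are those with $k\ge2$ in \eqref{eq:faa}.

If all the $a_i$ are less than $M$, these terms add up to at most $L^C(C/M)^M\le e^{-2M}$. Otherwise we put the factor of highest order in $L^2$ and the others in $L^\infty$. By \eqref{eq:multi}, each of the others gains a factor $2^{-a_i}$. They have order at most $M'/2$, so Sobolev's inequality and the induction hypothesis give
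\[\epsilon:=\sum_{1\le a\le M'/2}2^{-a}p_a^\infty\le\frac CM+Cr_0^{-5}\sum_{a\ge M}2^{-a}(a+5)^{5\vs}H_{M'-1}\le\frac CM .\]
The total contribution of these terms is at most
\[L^C\sum_{k\ge2}kC^k\epsilon^{k-1}H_{M'}\le L^CM^{-1}H_{M'} .\]

Let $H^{\rm s}$ be the sum $H_{M'}$ formed with $(Y-y,DY,\varpi)$ only, and $H^{\rm v}$ the one formed with $(\dot Y,D\dot Y)$. We apply \eqref{eq:ell} on each leaf and integrate over the leaves. After absorbing the term $L^CM^{-1}H^{\rm v}$, we find
\[H^{\rm v}\le L^C(H^{\rm s}+e^{-2M}),\qquad H^{\rm s}(t)\le H^{\rm s}(0)+L^C\int_0^t(H^{\rm s}+e^{-2M}).\]
Since $H^{\rm s}(0)\le e^{-2M}$, Gr\"onwall's lemma gives $H_{M'}\le e^{L^C}e^{-2M}\le e^{-M}$. This completes the induction.

By Sobolev's inequality, $[f]_m\le Cr_0^{-m-5}(m+5)^{5\vs}e^{-M}\le(2/r_0)^m$ for $m\ge M$. For $m<M$ the bound is part of the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
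Let $\mathcal H$ be the Hilbert space of periodic functions with
\[\|F\|_{\mathcal H}^2=\sum_{m\ge0}\big(\varrho^mm!^{-s}\|\nabla^mF\|_{H^2}\big)^2<\infty .\]
The space $H^2(\T^2)$ is an algebra, and $\|\nabla^k\xi(\id+F)\|_{H^2}\le C\|\nabla^k\xi\|_{C^2}$ when $\|F\|_{H^2}\le1$. So \eqref{eq:faa} holds with $H^2$ norms and with $s$ in place of $\vs$.

By \eqref{eq:multi} and Young's inequality for sequences, $\mathcal H$ is an algebra. For the same reasons, when $\varrho$ and $\|F\|_{\mathcal H}$ are small in terms of $s_0$ and $\varrho_0$,
\[\|\xi(\id+F)\|_{\mathcal H}+\|\nabla\xi(\id+F)\|_{\mathcal H}\le C\|\xi\|_{s_0,\varrho_0}.\]
It follows that $F\mapsto\xi(\id+F)$ is Lipschitz on a small ball of $\mathcal H$, with constant $C\|\xi\|_{s_0,\varrho_0}$. The same applies to the It\^o correction $\frac12\sum_i\xi_i\cdot\nabla\xi_i$, which is Gevrey of order $s_0$.

The equation for $\Phi_t-\id$ is therefore an It\^o equation in $\mathcal H$, with Lipschitz drift and Lipschitz Hilbert--Schmidt diffusion coefficient on that ball. It has a solution up to the exit time from the ball, which is almost surely positive \cite{DZ}. Evaluating at points shows that this solution is the flow. The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give H\"older continuity in $\mathcal H$ of any exponent below $1/2$. Finally, $\|F\|_{s,\varrho}\le C\|F\|_{\mathcal H}$.
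\end{proof}

\end{document}
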